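\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\cc{\mathbb C}\def\zz{\mathbb Z}\def\rr{\mathbb R}
\def\Bc{{\cal B}}\def\Dc{{\cal D}}\def\Sc{{\cal S}}
\def\Pc{{\cal P}}\def\Qc{{\cal Q}}\def\Jc{{\cal J}}
\def\cinfc{C^{\infty}_c}
\def\ch{\mathrm{ch}}\def\Ch{\mathrm{Ch}}\def\Td{\mathrm{Td}}
\def\tr{\mathrm{tr}}\def\Tr{\mathrm{Tr}}\def\Str{\mathrm{Str}}
\def\sh{\mathrm{sh}}\def\pr{\mathrm{pr}}\def\Ad{\mathrm{Ad}}
\def\loc{\mathrm{loc}}\def\dd{\mathbf d}
\def\al{\alpha}\def\om{\omega}\def\Om{\Omega}\def\la{\lambda}
\def\te{\theta}\def\ga{\gamma}\def\Si{\Sigma}\def\eps{\varepsilon}
\def\gt{\widetilde g}\def\eh{\hat e}
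\newcommand{\cqfd}{\hfill\rule{1ex}{1ex}\medskip}
\newcommand{\pf}{\noindent{\it Proof:} }

\begin{document}

\begin{center}
{\large\bf A LOCAL EQUIVARIANT INDEX THEOREM IN\\[1mm]
PERIODIC AND ENTIRE CYCLIC HOMOLOGY}
\vskip 0.6cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a locally compact group acting properly and cocompactly on a manifold, and let $D$ be an invariant elliptic operator. We represent the Chern character of the index of $D$ by an explicit cycle, made of integrals of equivariant characteristic forms over fixed manifolds. The identity holds in the periodic cyclic homology of $\cinfc(G)$, and in the entire cyclic homology of every admissible Banach completion. It replaces the heat kernel cycle of Perrot's equivariant index theorem by a local one. It also gives a fixed point formula for the pairing of the index with any cyclic cocycle, with no assumption on the structure of $G$ or on the support of the cocycle.
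\end{abstract}

\section{Introduction}

Let $G$ be a second countable locally compact group acting smoothly and properly on a manifold $M$, with compact quotient, and let $D$ be an invariant elliptic operator on a graded bundle $E=E_+\oplus E_-$. The assembly map gives an index $\mu(D)$ in the $K$-theory of the convolution algebra $\Dc=\cinfc(G)$. It therefore gives one for every \emph{admissible completion} $\Bc=L^1(G,\sigma\,dg)$, where $\sigma>0$ is a continuous submultiplicative weight.

For differential operators of order one, Perrot \cite[Theorem 5.1]{P} expressed $\ch\circ\mu(D)\in HE_0(\Bc)$ as the cup-product of a heat kernel cocycle with the Chern character of a canonical idempotent $e$. For Dirac operators he also computed the pointwise small time limit of the resulting cycle \cite[Corollary 5.3]{P}. When $G$ is not discrete, this limit is in general discontinuous and cannot serve as a representative of the class. For $\rr^2$ acting on itself it vanishes almost everywhere, although the index pairs nontrivially with the fundamental cocycle of $\Dc$. Our purpose is to give a local formula for the class itself, for all groups and all elliptic operators.\\

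The question reduces to the case where $M$ is connected and $G$ is a Lie group acting faithfully on $E$ (section \ref{sass}), and we write the formula in that case. A noncommutative $n$-form over $\Dc$ is a function on $G^n\cup G^{n+1}$. We denote by $g$ the product of the coordinates of a point $\gt$ of this space. A sum over $\ga e^X=g$ runs over the pairs $(\ga,X)\in G\times\mathfrak g$ with $\Ad_\ga X=X$ and $\ga e^X=g$. Our main result is Theorem \ref{tind}:

\begin{theorem}\label{t1}
Let $D$ be any $G$-invariant elliptic pseudodifferential operator. For $n$ even, the finite sums
\begin{equation}\label{main}
\ch^{\loc}_n(D)(\gt)=\sum_{\ga e^X=g}\ \int_{M^\ga}\Theta(\ga,X)\ \mathrm I(D)(\ga,X)\ \ch_n(e,X)(\gt)
\end{equation}
are smooth compactly supported functions of $\gt$. They form a cycle which represents $\ch\circ\mu(D)$ in $HP_0(\Dc)$, and in $HE_0(\Bc)$ for every admissible completion $\Bc$.
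\end{theorem}

Here $\mathrm I(D)$ is the index density of the symbol on the fixed manifold $M^\ga$. For a Dirac operator it is the Atiyah-Segal-Singer integrand, with each curvature replaced by the equivariant curvature at $X$. The form $\ch_n(e,X)$ is obtained by inserting the flow of $X$ into Perrot's form $\ch_n(e)$. The form $\Theta$ is an equivariantly closed partition of unity, independent of the symbol. All three are defined in section \ref{sind}. The assembly map in odd degree is defined in \cite{P} through the even one for $\zz\times G$ acting on $\rr\times M$, so odd classes are covered too. For traces the formula simplifies (Corollary \ref{ctr}).

\begin{corollary}
Suppose $G$ is unimodular, and let $c$ be a cut-off function on $M$. For every conjugation invariant distribution $\varphi$ on $G$,
\begin{equation}\label{trace}
\langle\varphi,\mu(D)\rangle=\varphi\Big(g\mapsto\sum_{\ga e^X=g}\int_{M^\ga}c^2\,\Theta(\ga,X)\,\mathrm I(D)(\ga,X)\Big)\ .
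\end{equation}
\end{corollary}

Local formulas were known for particular groups or particular cocycles. For compact groups they are due to Atiyah, Segal and Singer, and to Berline and Vergne \cite{BV,BGV}. For discrete groups, the theorem of Connes and Moscovici \cite{CM} has been extended to delocalized cocycles in \cite{CWW,PPST}. For noncompact Lie groups, Pflaum, Posthuma and Tang \cite{PPT} treat the cocycles coming from differentiable group cohomology, which are supported on $g=1$; see also \cite{WW}. Hochs and Wang \cite{HW} treat semisimple orbital integrals on semisimple groups. Hochs, Song and Tang \cite{HST} treat higher orbital integrals on connected linear reductive groups, and these determine the index in $K_*(C^*_rG)$ for such groups. Nistor \cite{N} and Gastaldi \cite{Ga} compare the periodic cyclic homology of crossed products by an almost connected Lie group and by its maximal compact subgroup. Theorem \ref{t1} allows any group, whether or not it is reductive, unimodular or almost connected, and any cocycle. It is moreover an identity of homology classes, which cocycles need not separate.\\

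We use no heat kernel asymptotics. Evaluating a local cocycle on the Bott class of the diagonal gives an element $u$ of a commutative ring. The Thom isomorphism shows that $u$ is idempotent, while $1-u$ vanishes on the fixed points and is therefore topologically nilpotent. Hence $u=1$, and the theorem follows from Kasparov's Poincar\'e duality \cite{K1,K2}.

Several tools are borrowed. The passage to the $X$-complex follows \cite{P}, and Proposition \ref{pred} contains a variant of the main theorem of that paper. Our cyclic forms are modelled on Dupont's simplicial forms \cite{Du}, and Lemma \ref{lhom}(iii) is in the spirit of \cite{Te}. The local cochains come from Block and Getzler \cite{BG} and the method of descent \cite{DV}, the transport $U$ from Bismut \cite{Bi}, and the cut-off $\kappa$ from Paradan \cite{Pa}.\\

Section \ref{scyc} sets up a model of equivariant cyclic cohomology with strictly commutative products. Section \ref{sass} relates it to the assembly map. The local cocycles are studied in section \ref{sloc}, and section \ref{sind} contains the index theorem and examples.

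\section{Equivariant cyclic cohomology}\label{scyc}

In this section $G$ is a Lie group. The Koszul sign rule is used throughout.

Let $\Lambda^m$ be the space of nondecreasing real sequences $(t_l)_{l\in\zz}$ with $t_{l+m+1}=t_l+1$. Put $s_l=t_{l+1}-t_l$. Each face $\{s_l=0\}$ is a copy of $\Lambda^{m-1}$. Let $\Sc_m$ be the algebra of smooth forms on $\Lambda^m$ invariant under simultaneous translation of the $t_l$, and let $\iota$ be the contraction with the generator of this translation. Then
$$
\partial=d+\iota\quad\mbox{satisfies}\quad\partial^2=0\ ,\quad\partial(dt_l)=1\ .
$$
Sums and products over $l$ run over one period. A \emph{cyclic form} is a sequence $\om_m\in\Sc_m$ of bounded degree, invariant under the shift $\sh:(t_l)\mapsto(t_{l+1})$, such that $\om_m$ restricts to $\om_{m-1}$ on every face. With $\Delta^m=\{0\le t_1\le\dots\le t_m\le1\}$, set
\begin{equation}\label{oint}
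\oint\om=\om_0|_{t_0=0}+\sum_{k\ge1}\frac{(2k)!}{k!}\int_{\Delta^{2k}}\Big(\om_{2k}(0,t_1,\dots,t_{2k})-\frac12\,\om_{2k-1}(t_1,\dots,t_{2k})\Big)\ .
\end{equation}
This is a finite sum. It vanishes on odd forms, and $\oint1=1$.

\begin{lemma}\label{lint}
$\oint\partial\om=0$ for every cyclic form $\om$.
\end{lemma}
\pf Let $A_m(\om)$ and $B_m(\om)$ be the integrals over $\Delta^m$ of $\om_m(0,t_1,\dots,t_m)$ and of $\om_{m-1}(t_1,\dots,t_m)$. Stokes' formula gives
$$
A_{2k}(d\om)=-A_{2k-1}(\om)\ ,\qquad B_{2k}(d\om)=B_{2k-1}(\om)-2A_{2k-1}(\om)\ .
$$
We have $B_{2k}(\iota\om)=0$ for degree reasons. The number $A_{2k}(\iota\om)$ is the integral of $\om_{2k}$ over a fundamental domain for $\sh^{2k+1}$, and $B_{2k+1}(\om)$ is its integral over a fundamental domain for $\sh$. Thus $A_{2k}(\iota\om)=(2k+1)B_{2k+1}(\om)$, and the sum telescopes. \cqfd

\begin{definition}
A \emph{cochain} on a $G$-algebra $A$ is a sequence of multilinear maps $\al_m(g;a_0,\dots,a_m)\in\Sc_m$, depending on $g\in G$ and of bounded form degree, such that
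\begin{align*}
\al_m(g;a_0,\dots,a_m)&=\al_m(hgh^{-1};ha_0,\dots,ha_m)=\sh^*\al_m(g;a_1,\dots,a_m,ga_0)\ ,\\
\al_m(g;a_0,\dots,a_m)|_{s_l=0}&=\al_{m-1}(g;\dots,a_la_{l+1},\dots)\qquad(0\le l<m)\ .
\end{align*}
The differential is $\partial$, acting on the values.
\end{definition}

Let $N$ be a proper $G$-manifold with an invariant metric. Let $N_m\cong G\times N^{m+1}$ be the space of pairs $(g,(y_l)_{l\in\zz})$ with $y_{l+m+1}=gy_l$, and $I_m\subset N_m$ the subset where the sequence is constant. A cochain on $N$ is a cochain on $\cinfc(N)$ given for each $g$ by distributions on $N^{m+1}$. We apply it to functions on $N_m$, with $g$ as a parameter. It is \emph{of class $C^q$} if it maps $C^{q'}_c(N_m)$ continuously to $C^q(G;\Sc_m)$ for some $q'$ independent of $m$, and \emph{smooth} if this holds for all $q$. When $N$ is $G$-compact, we require each $\al_m$ to have $G$-compact support in $N_m$.

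A \emph{chain} on $N$ is a sequence of functions $\psi_m:N_m\to\Sc_m$ of bounded form degree, invariant under $G$ and under the simultaneous shift of $t$ and $y$, such that $\psi_m$ restricts to $\psi_{m-1}$ on $\{s_l=0,\ y_l=y_{l+1}\}$.

Under pointwise multiplication, smooth chains form a graded commutative differential algebra, and cochains form a differential module over it. The tensor product of distributions gives a cochain $\al\times\al'$ on $N\times N$. Suppose $N$ is $G$-compact, and let $\beta$ be a chain on $N\times N$ supported where $\min_ld(x_l,y_l)$ is bounded. Applying $\al$ to the variables $x$, or to the variables $y$, gives chains $\al\backslash\beta$ and $\beta/\al$ on $N$. All these products obey the Leibniz rule. We write $\sim$ for equality modulo $\partial$ of a smooth element.\\

Some of our objects are only finitely differentiable. A \emph{family} of chains or cochains is a differential form $\al(\la)+d\la\,\al'(\la)$ on a half-line, locally with values in a finite dimensional space of chains or cochains, whose class of differentiability tends to infinity with $\la$. Its differential is $\partial+d_\la$. Smooth elements are constant families. We write $\approx$ for equality modulo the differential of a family.

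A family of cochains on $N$ is \emph{tame} if, for some $R$ independent of $m$ and $\la$, it is smooth outside the set where $d(y_l,y_{l'})\le R$ for all $|l-l'|\le m+1$. We fix a smooth step function $\chi_+$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

A \emph{kernel} for a $G$-bundle $W\to N$ is a smooth invariant section $w(y,y')\in\mathrm{Hom}(W_{y'},W_y)$ with $w(y,y)=1$. It defines a closed chain
$$
\Ch(W,w)_m=\tr\big(w(y_0,y_1)\cdots w(y_m,y_{m+1})\,g\big)\ .
$$
Finally, let $\varrho$ be a smooth invariant function on $N\times N$, positive off the diagonal and equal to the squared distance near it. On $N_m\setminus I_m$ put
$$
\eta=\frac{\sum_l\varrho(y_l,y_{l+1})\,dt_l}{\sum_l\varrho(y_l,y_{l+1})}\ .
$$
This satisfies the axioms of a chain away from $I_m$, and $\partial\eta=1$.

\begin{lemma}\label{lhom}
(i) The pull-backs of a closed cochain by smoothly homotopic equivariant homomorphisms are cohomologous.\\
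(ii) Up to $\sim$, the chain $\Ch(W)=\Ch(W,w)$ is independent of $w$.\\
(iii) Let $N$ be $G$-compact. For every $q$ there is a $j$ with the following property. If a smooth chain $\psi$ vanishes to order $j$ on every $I_m$, then $\eta\psi$, extended by zero, is a chain of class $C^q$.
\end{lemma}
\pf (i) For a path of homomorphisms $\rho_r$, a primitive of the difference is
\begin{equation}\label{hom1}
\sum_ldt_l\int_0^1\al_m(g;\rho_ra_0,\dots,\dot\rho_ra_l,\dots,\rho_ra_m)\,dr\ .
\end{equation}
On the face $s_l=0$, the terms $l$ and $l+1$ combine by the Leibniz rule, so this is a cochain.

(ii) Interpolate linearly between two kernels, and write $w_l=w_r(y_l,y_{l+1})$. A primitive is
\begin{equation}\label{hom2}
\sum_ldt_l\int_0^1\tr(w_0\cdots\dot w_l\cdots w_m\,g)\,dr\ .
\end{equation}
This is a chain because $w_l=1$ and $\dot w_l=0$ on the $l$-th face.

(iii) By the slice theorem, the action is analytic in suitable coordinates near each orbit. The inequality of \L ojasiewicz \cite{Lo} gives locally $d(y,gy)\ge C\,\mathrm{dist}((g,y),I_0)^L$, and by cocompactness one exponent $L\ge1$ works everywhere. Let $\epsilon$ be the distance to $I_m$. Locally the denominator of $\eta$ is then at least $C_m\epsilon^{2L}$. Hence the derivatives of order at most $q+1$ of $\eta\psi$ are $O(\epsilon^{\,j-q-1-2L(q+2)})$, and it suffices to make this exponent positive. \cqfd

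Formula (\ref{hom1}) also applies when the multilinear maps take values in chains, or in a complex. Applied to homomorphisms out of $\cc$, it shows that the value of a closed cochain on an invariant idempotent depends, up to a boundary, only on its class in $K_0$.

\section{Analytic assembly map}\label{sass}

We use left Haar measure and left actions; the inversion of $G$ converts these conventions into those of \cite{P}. Fix invariant metrics and connections on $M$ and $E$. Fix also a cut-off function $c\in\cinfc(M)$, with $\int_Gc(g^{-1}x)^2dg=1$. The canonical idempotent of $\cinfc(M)\rtimes G$ is $e(g)=c\cdot g(c)$.

Let $P\to M$ be the bundle of orthonormal frames of $TM$ and of $E$, with compact structure group $K$. Choose $c$ supported in one component $M_i$ from each of the finitely many orbits of components. The stabilizer $G_i$ of $M_i$ is open in $G$. The subgroup $N_i$ acting trivially on $P|_{M_i}$ is compact, and $G_i/N_i$ is a Lie group acting freely and properly on $P|_{M_i}$. The formulas below show that $\mu(D)$ is the sum of the images of the indices of $D|_{M_i}$ under the homomorphisms $\cinfc(G_i/N_i)\to\Dc$, given by pull-back and extension by zero. Here $\Dc$ is meant in Bruhat's sense if $G$ is not a Lie group. These homomorphisms extend to admissible completions, if on $G_i/N_i$ we take the maximum of $\sigma$ over each coset. \emph{We may therefore assume from now on that $G$ is a Lie group acting freely on $P$.}

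We shall work on the sphere bundle $\pi:\Si\to M$ of $T^*M\oplus\rr$, which is the fibrewise compactification of $T^*M$. It has even dimension, and an invariant spin$^c$ structure extending that of the almost complex manifold $T^*M$. Let $i:M\to\Si$ be the zero section. We keep the names $c$, $e$, $P$ for the pull-backs to $\Si$.\\

We have $\Om^0\Dc=\Dc$, and $\Om^n\Dc=\cinfc(G^n\cup G^{n+1})$ for $n\ge1$. Let $T\Dc$ be the algebra $\prod_k\Om^{2k}\Dc$ with the Fedosov product. Its $X$-complex is $\prod_n\Om^n\Dc$, with a differential $\partial_X$ which changes $n$ by $\pm1$, and it computes $HP_*(\Dc)$. The sequences in $\prod_n\Om^n\Bc$ whose norms grow at most exponentially compute $HE_*(\Bc)$. See \cite{CQ,Me} or \cite[section 2]{P}.

We regard a form as a superposition of words $r=g_0\,dg_1\cdots dg_n$ or $dg_1\cdots dg_n$, and write $|r|\in G$ for the product of the letters. For a $G$-algebra $A$, the rule $(a\,r)(a'r')=a\,|r|(a')\,rr'$ defines an algebra $A\rtimes T\Dc$. An idempotent $e\in A\rtimes G$ gives an idempotent
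$$
\eh=e+\sum_{k\ge1}\frac{(2k)!}{(k!)^2}\Big(e-\frac12\Big)(de\,de)^k\ \in A\rtimes T\Dc\ ,
$$
where $d$ acts only on the group variables. For $r_0,\dots,r_m\in T\Dc$, with indices read cyclically, put
$$
\xi(r_0,\dots,r_m)=\sum_ls_l\,x_l-\sum_ldt_l\,x'_l\ ,\quad x_l=r_{l+1}\cdots r_{l-1}r_l\ ,\quad x'_l=\natural\,r_{l+1}\cdots r_{l-1}\dd r_l\ .
$$
This is compatible with the faces and the shift. It is closed for $\partial+\partial_X$, because $\partial_Xx_l=\sum_jx'_j$ and $\partial_Xx'_l=x_l-x_{l-1}$. For a cochain $\al$ on $A$, and words $r_l$ with $g_l=|r_l|$, define
\begin{gather*}
\hat\al(a_0r_0,\dots,a_mr_m)=\al_m(g_0\cdots g_m;\,a_0,\,g_0a_1,\,g_0g_1a_2,\dots)\ \xi(r_0,\dots,r_m)\ ,\\
\langle\al,e\rangle=\oint\hat\al(\eh,\dots,\eh)\ .
\end{gather*}
By Lemma \ref{lint}, $\partial_X\langle\al,e\rangle=\langle\partial\al,e\rangle$. By (\ref{hom1}), smoothly homotopic idempotents give homologous cycles.

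\begin{lemma}\label{lest}
Let $\al$ be a cochain of class $C^q$ on $\Si$. The components of $\langle\al,e\rangle$ are compactly supported functions of class $C^q$, and they form an entire chain over every $\Bc$. For a tame family, each component is smooth outside a compact set independent of $\la$.
\end{lemma}
\pf Only finitely many $m$ contribute. Expanding the Fedosov products, we write the $n$-th component as a sum of at most $C^{n+1}$ terms, with coefficients at most $C^{n+1}$. Each term is the push-forward of a function of at most $n+C$ variables $h_j$, under a map which multiplies groups of cyclically consecutive variables. The $h_j$ range over the support of $e$. The function is a value of $\al$, integrated over a simplex, on products of translates of the $e(h_j)$. This proves the first assertion.

The group acts by isometries, and $\al$ is invariant, of finite order and with $G$-compact support. So the function is bounded by $C^{n+1}$. As $\sigma$ is submultiplicative, the norm in $\Om^n\Bc$ grows at most exponentially.

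If a coordinate of $\gt$ equals $h$, the test functions are supported where $y_l\in h'\,\mathrm{supp}\,c$ and $y_{l'}\in h'h\,\mathrm{supp}\,c$, for some $h'$ and some $|l-l'|\le m+1$. The last assertion follows, since $\{h:d(\mathrm{supp}\,c,h\,\mathrm{supp}\,c)\le R\}$ is compact. \cqfd

We next write Connes' character \cite{C} as a cochain. Let $\Pc$ be the algebra of pairs $b=(b^+,b^-)$ of pseudodifferential operators of order $0$ on $E$, with compactly supported kernels, such that $b^+-b^-$ has order $-1$. Let $\Pc^\infty$ be the subalgebra where $b^+-b^-$ is smoothing. A pair acts diagonally on the graded space $L^2(E)\oplus L^2(E)$, and we let $F$ exchange the two summands. The element $\tilde b(t)=b-dt\,[F,b]$ is killed by $\partial+[F,\,\cdot\,]$. Let $\Pi_j$ be the part of form degree $j$ of $\tilde b_0(t_0)\cdots\tilde b_m(t_m)$. Then
$$
\tr_k(g;b_0,\dots,b_m)=k!\,\Str(\Pi_{2k}\,g)
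$$
is a closed cochain on $\Pc$, of class $C^q$ in $g$ as soon as $2k-1>\dim M+q$. On $\Pc^\infty$ it is defined and smooth for all $k\ge0$, with $\tr_0=\Tr((\Pi_0^+-\Pi_0^-)g)$.

Let $Y_l=\Str(\tilde b_0\cdots\tilde b_lF\tilde b_{l+1}\cdots\tilde b_m\,g)$. Since $[F,F]=2$, we have $\partial Y_l=2\sum_j\Str(\Pi_jg)$. Also
$$
\sum_lds_l\,Y_l=\sum_ldt_l\,(Y_{l-1}-Y_l)=-\sum_jj\,\Str(\Pi_jg)\ .
$$
So the part $h_k$ of degree $2k+1$ of $-\frac{k!}2\sum_ls_lY_l$ is a cochain with $\partial h_k=\tr_{k+1}-\tr_k$. Put
\begin{equation}\label{fam}
\mathbf{tr}=\tr_0+(\partial+d_\la)\sum_{k\ge0}\chi_+(\la-k)\,h_k\ .
\end{equation}
For $\la\in[k,k+1]$ this involves only $\tr_k$, $\tr_{k+1}$ and $h_k$. For large $\la$ it is therefore a closed family on the whole of $\Pc$.\\

Let $Q:E_+\to E_-$ be a properly supported invariant operator of order $0$ representing $[D]$, and let $Q'$ be a properly supported invariant parametrix. Denote by $1_\pm$ the projections onto $E_\pm$. As in \cite[section 3]{P}, set
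$$
T=\begin{pmatrix}1-Q'Q&Q'\\2Q-QQ'Q&QQ'-1\end{pmatrix}\ ,\qquad\Phi(A)(g)=c\,A\,g(c)\ .
$$
Then $T^2=1$, the operator $T1_+T-1_-$ is smoothing, and $\Phi$ is multiplicative on invariant operators. The index $\mu(D)$ is the difference class of the idempotent $\eps=(\Phi(T1_+T),\Phi(1_-))\in\Pc^\infty\rtimes G$. Its Chern character is the trace of the difference of the two lifts, that is, $\langle\tr_0,\eps\rangle$. Define
$$
\rho:\cinfc(\Si)\to\Pc\ ,\quad\rho(f)=\big(T1_+(i^*f)T,\ 1_-\,i^*f\big)\ ,\qquad\mathbf a=\rho^*\mathbf{tr}\ .
$$
Each term of $\mathbf a$ depends only on some products of consecutive $f_l$, whose number is bounded in terms of $\la$. Its order is therefore independent of $m$, and $\mathbf a$ is a closed family of cochains on $\Si$. It is smooth off $I_m$, because a pseudodifferential operator placed between functions with disjoint supports is smoothing.

\begin{proposition}\label{pred}
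Let $\tau$ be a smooth closed even cochain on $\Si$ such that $\mathbf a-\tau$ is the differential of a tame family. Then $\langle\tau,e\rangle$ represents $\ch\circ\mu(D)$ in $HP_0(\Dc)$ and in every $HE_0(\Bc)$.
\end{proposition}
\pf Since $[T,c]$ has order $-1$, the elements
$$
x=(\Phi(T1_+)T,\ \Phi(1_-))\ ,\qquad y=(T\Phi(1_+T),\ \Phi(1_-))
$$
belong to $\Pc\rtimes G$. They satisfy $xy=\eps$, $yx=\rho(e)$, $xyx=x$ and $yxy=y$. Hence the idempotents
$$
\begin{pmatrix}xy\cos^2r&x\cos r\sin r\\y\cos r\sin r&yx\sin^2r\end{pmatrix}
$$
join $\eps$ to $\rho(e)$. By (\ref{fam}), this homotopy and the hypothesis,
$$
\langle\tr_0,\eps\rangle\approx\langle\mathbf{tr},\eps\rangle\approx\langle\mathbf a,e\rangle\approx\langle\tau,e\rangle\ .
$$
So $\zeta=\langle\tr_0,\eps\rangle-\langle\tau,e\rangle$ equals $(\partial_X+d_\la)(H+d\la\,H')$ for a family of odd forms.

This family has the three properties listed in Lemma \ref{lest}. For the last step this is the lemma itself. For the first two steps its proof applies, with the invariant submultiplicative norm $\|b\|+\|b^+-b^-\|_{p}$, where $\|\cdot\|_p$ is a Schatten norm with $p=\dim M+1$. In those steps a term is smooth as soon as some coordinate of $\gt$ moves $\mathrm{supp}\,c$ off itself, since it then contains a smoothing factor. Fixing one large $\la$ proves the assertion about $HE_0(\Bc)$.

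Now choose $\la_N\nearrow\infty$ such that the family is of class $C^N$ beyond $\la_N$. Put $H_N=H(\la_N)$ and $J_N=\int_{\la_N}^{\la_{N+1}}H'd\la$. Then $\zeta=\partial_XH_N$ and $H_{N+1}-H_N=\partial_XJ_N$. Choose smooth forms $J'_N$ such that, in each degree, $J_N-J'_N$ has $C^N$ norm at most $2^{-N}$ and is supported in a compact set independent of $N$. Then
$$
H_L-\partial_X\sum_{N<L}J'_N+\partial_X\sum_{N\ge L}(J_N-J'_N)
$$
is a compactly supported primitive of $\zeta$ of class $C^L$. It does not depend on $L$, so it is smooth. \cqfd

\section{Local Chern character}\label{sloc}

For $X\in\mathfrak g$, we also write $X$ for the vector field generating $e^{tX}$, and put $d_X=d-\iota_X$. For an invariant connection with curvature $\Om$, let $\nu(X)$ be the vertical part of $X$, and $R(X)=\Om-\nu(X)$ the equivariant curvature. If $W$ is a $G$-bundle and $\Ad_\ga X=X$, the form $\ch(W)(\ga,X)=\tr(\ga e^{-R(X)})$ on the fixed set of $\ga$ is $d_X$-closed \cite[chapter 7]{BGV}.

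Fix an invariant inner product on $\mathfrak k$. Since $G$ acts freely on $P$,
$$
\|X\|_x=\max\big(|X_M|,|\nu^P(X)|\big)(\pi x)\qquad(x\in\Si)
$$
is an invariant family of norms on $\mathfrak g$. We scale the metric of $\Si$ so that $|X_\Si(x)|\le\|X\|_x$. If $gx=x$, the action of $g$ on $P_x$ defines a conjugacy class $[g]_x\subset K$, which is locally constant on $\Si^g$.

Fix $z\in K$ for the rest of this section. We say that $(\ga,X,x)$ has \emph{type $z$} if $\ga x=x$, $z\in[\ga]_x$ and $\Ad_\ga X=X$. Centralizers and their Lie algebras are denoted by subscripts. For $\delta>0$, let $U_z\subset K$ be the set of conjugates of the elements $ze^Y$ with $Y\in\mathfrak k_z$ and $|Y|<\delta$. It is open if $\delta$ is small. Call a triple of type $z$ \emph{small} if $\|X\|_x\le10\delta$.

\begin{lemma}\label{lchart}
The following holds for every sufficiently small $\delta$.\\
(i) The small triples form a $G$-compact set. At each of them the map $G\times_{G_\ga}\mathfrak g_\ga\to G$, $(h,X)\mapsto h\ga e^Xh^{-1}$, is a local diffeomorphism.\\
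(ii) If two small triples satisfy $\ga e^X=\ga'e^{X'}$ and $d(x,x')\le10\delta$, then $(\ga,X)=(\ga',X')$.\\
(iii) If $gx=x$ and $[g]_x\subset U_z$, then $g=\ga e^X$ for a triple $(\ga,X,x)$ of type $z$ with $X_\Si(x)=0$ and $\|X\|_x<\delta$.
\end{lemma}
\pf Take $P$ over $\Si$, and let $\bar P=G\backslash P$, a compact $K$-manifold. A point $p$ lies over $\bar P^z$ exactly when $pz=\ga p$ for some $\ga$, which is then unique. Choose a $K$-invariant connection on the $G$-bundle $P\to\bar P$. Horizontal lifts of paths in the compact manifold $\bar P^z$ preserve this equation. Hence the pairs $(\ga,x)$ of type $z$ form a $G$-compact space, which is a finite disjoint union of manifolds $G\times_{G_\ga}\Si'$, with $\Si'$ open and closed in $\Si^\ga$.

The operator $\Ad_\ga$ preserves a norm, so it is semisimple. The map in (i) is therefore a local diffeomorphism at $X=0$, and (i) follows by cocompactness. If (ii) failed for a sequence $\delta\to0$, then after translation and extraction both triples would converge to one point $(\ga,0,x)$. This contradicts local injectivity.

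For (iii), write $gp=pze^Y$. For $Y\in\mathfrak k_z$ small, the fixed points of $ze^Y$ in $\bar P$ are fixed by $z$ and by all $e^{tY}$; see \cite{BG,DV}. Define $\ga$ and $X$ by $\ga p=pz$ and $e^{tX}p=pe^{tY}$. \cqfd

We also take $\delta$ so small that $10\delta$ is less than the injectivity radius of $\Si$, that $\|\cdot\|_y\le2\|\cdot\|_x$ when $d(x,y)\le2\delta$, and that $\{ze^Y:Y\in\mathfrak k_z,\ |Y|<11\delta\}$ is a slice for conjugation in $K$.

An \emph{equivariant form} is a $G$-invariant family of forms $\om(\ga,X)$ on $\Si^\ga$, twisted by the orientation bundle, smooth in $X$, and supported on small triples of type $z$. For a function $f$ on $\Si$, let $f_t$ be the restriction of $f\circ e^{tX}$ to $\Si^\ga$, and put $\tilde f(t)=f_t-dt\,df_t$. Define
\begin{equation}\label{tau}
\tau_\om(g;f_0,\dots,f_m)=\sum_{\ga e^X=g}\int_{\Si^\ga}\om(\ga,X)\,\tilde f_0(t_0)\cdots\tilde f_m(t_m)\ .
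\end{equation}
The map $f_0\otimes\dots\otimes f_m\mapsto\prod_l\tilde f_l(t_l)$ extends to an algebra homomorphism $f\mapsto\tilde f$ on $C^\infty(\Si^{m+1})$.

We also attach a chain to each smooth central function $\te$ on $K$. Fix a kernel $\chi$ for the trivial line bundle, supported within the injectivity radius. Set
$$
[\te]_m=\prod_l\chi(y_l,y_{l+1})\cdot\te(\mathrm{hol})\ ,
$$
where $\mathrm{hol}$ is the action of $g$ on $P_{y_0}$ followed by parallel transport along the geodesic polygon $y_{m+1},\dots,y_0$. This is a closed chain. It vanishes near the points of $I_m$ where $[g]_y$ lies outside the support of $\te$.

\begin{lemma}\label{ltau}
$\tau_\om$ is a smooth cochain, and $\partial\tau_\om=\pm\tau_{d_X\om}$. If $d_X\om=0$, then
$$
\Ch(W)\,\tau_\om\sim\tau_{\ch(W)\om}\ ,\qquad[\te]\,\tau_\om\sim\tau_{\te_P\,\om}\ ,
$$
where $\te_P=\te(\ga e^{-R^P(X)})$ is defined by Taylor expansion.
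\end{lemma}
\pf By Lemma \ref{lchart}(i), the sum (\ref{tau}) is finite and smooth in $g$. Its form degree is at most $\dim\Si$. It is translation invariant because $e^{tX}$ preserves $\om(\ga,X)$, and shift invariant because $g=e^X$ on $\Si^\ga$. The map $f\mapsto\tilde f(t)$ is multiplicative and $(\partial+d_X)\tilde f=0$. This gives the face relations and, by Stokes' formula, the value of $\partial\tau_\om$.

We describe the next construction in the generality needed later. Let $\phi$ be a smooth map from $\Si^\ga$ to the base of a bundle $W$ with connection. Pull $W$ back to $\rr\times\Si^\ga$ by $(t,x)\mapsto\phi(e^{tX}x)$. This map is constant along the vector field $\partial_t-X$. Hence the square of
$$
\mathbb A=\nabla+\iota_{\partial_t}-\iota_X-dt\,\Om
$$
is the covariant Lie derivative along that field. For a section $\varsigma$ of $W$, the pull-back $\tilde\varsigma=\varsigma-dt\,\nabla\varsigma$ satisfies $\mathbb A\tilde\varsigma=0$. Write $\mathbb A=\mathbb A'_t+\iota_{\partial_t}+dt\,(\nabla_{\partial_t}-\Om_t)$, and let $U(t,t')$ be the transport from $t'$ to $t$ for the operator $\nabla_{\partial_t}-\Om_t$. Since $\mathbb A^2$ has no $dt$ component, this operator commutes with $\mathbb A'_t$. So $U(t,t')$ is \emph{closed}, in the sense that it intertwines the operators $\mathbb A$ at times $t'$ and $t$.

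Now let $\phi$ be the inclusion and let the connection be invariant. Multiplication by $\Ch(W,w)$ inserts in (\ref{tau}) the factor $\tr(\prod_l\tilde w(t_l,t_{l+1})\,g)$. Both $\tilde w$ and $U$ are closed, and equal to $1$ on $t=t'$. Formula (\ref{hom2}) therefore allows us to replace $\tilde w$ by $U$. In the trivialization given by the action of $e^{tX}$, we have $U(t,t')=e^{-(t'-t)R(X)}$. The inserted factor thus becomes $\ch(W)(\ga,X)$.

For $[\te]$, expand $\te$ in irreducible characters. Apply the above to the associated bundles, with the kernels given by $\chi$ times parallel transport. Every seminorm of the primitives is polynomially bounded in the highest weight, and the coefficients of $\te$ decrease rapidly. So the series of primitives converges. \cqfd

Let $S$ be the spinor bundle of $\Si$, with an invariant connection. On $S^*$ let $\Gamma$ be the grading and $\mathrm{cl}$ the Clifford multiplication, with $\mathrm{cl}(v)^2=|v|^2$. The Bott element of $T\Si$ is $[p]-[p_-]$, where
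$$
p(v)=\tfrac12\big(1+\Gamma\cos\vartheta(|v|)+\mathrm{cl}(v/|v|)\sin\vartheta(|v|)\big)\ ,\qquad p_-=\tfrac12(1-\Gamma)\ ,
$$
and the angle $\vartheta$ is $0$ near $0$ and $\pi$ on $[\delta,\infty)$.

Integrate the form $\ch(p)-\ch(p_-)$ over the fibres of $T\Si^\ga\to\Si^\ga$. The Chern-Weil map commutes with fibre integration. By the localization formula in one fibre \cite[chapter 7]{BGV}, the result is the characteristic form of the analytic function
\begin{equation}\label{J}
Y\mapsto\Str_{S^*}(\ga e^Y)/\mathrm{Eul}(Y|_{T\Si^\ga})\ .
\end{equation}
Here $\mathrm{Eul}$ is the multiple of the Pfaffian which occurs in that formula. The function (\ref{J}) does not vanish at $0$. Shrinking $\delta$, we may thus assume that its characteristic form is invertible on small triples. We denote the inverse by $\Td(\ga,X)$. It is the usual fixed point integrand of the spin$^c$ Dirac operator of $\Si$, with equivariant curvatures.

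Let $f\in\cinfc(-4,4)$ be equal to $1$ on $[-2,2]$, and let $X^\flat$ be the one-form on $M$ dual to $X$. On the components of type $z$ put
$$
\kappa(\ga,X)=f\big(\delta^{-2}(|X_M|^2-dX^\flat)\big)\ f\big(\delta^{-2}|R^P(X)|^2\big)\ ,
$$
and put $\kappa=0$ on the others. This form comes from $M^\ga$ and is $d_X$-closed. It equals $1$ where $\|X\|_x\le\delta$ and $0$ where $\|X\|_x\ge2\delta$. We write $\tau=\tau_{\kappa\Td}$.\\

On $\Si\times\Si$, let $B^+$ be the range of $p(\exp_x^{-1}y)$ in $\pr_1^*S^*$, and let $B^-$ be the range of $p_-$. These bundles coincide where $d(x,y)\ge\delta$. Compress a kernel $w(x,x')$ of $S^*$ to both, and put
$$
\beta=\Ch(B^+)-\Ch(B^-)\ .
$$
This chain is supported where $d(x_l,y_l)\le\delta$ for some $l$.

\begin{lemma}\label{ldiag}
For closed even cochains $\al,\al'$ and a closed even chain $\psi$ on $\Si$, all smooth,
$$
(\al\backslash\beta)\,\al'\sim(\beta/\al')\,\al\ ,\qquad(\psi\al)\backslash\beta\sim\psi\,(\al\backslash\beta)\ .
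$$
If $\al'$ is a family, the first relation holds with $\approx$.
\end{lemma}
\pf Moving along short geodesics, choose an equivariant homotopy $\phi_r:\Si\times\Si\to\Si$ with $\phi_0=\pr_1$, with $\phi_1=\pr_2$ where $d(x,y)<2\delta$, and with $d(\phi_r,\pr_1)\le3\delta$. For a function $f$ on $\Si_m$, let $L_0f$ be the primitive (\ref{hom1}) of $\phi_1^*f-\phi_0^*f$. Put
$$
Lf=\beta\,L_0f+\eta\,\beta\,(\pr_2^*f-\phi_1^*f)\ ,
$$
where $\eta$ is the form attached to $\Si\times\Si$. Near any constant sequence, either $\beta$ or $\pr_2^*f-\phi_1^*f$ vanishes, so $Lf$ is smooth. The operator $L$ is compatible with the faces, the shift and $G$, and $\partial Lf=\beta(\pr_2^*f-\pr_1^*f)$. The required primitives are $(\al\times\al')\circ L$ and $\al\backslash L\psi$. \cqfd

\begin{proposition}\label{pu}
There is a smooth closed chain $u\sim\tau\backslash\beta$ with the following properties.\\
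(i) $u=1$ at the points of $I_m$ where $[g]_y\subset U_z$.\\
(ii) If $\te$ is supported in $U_z$, then $[\te]\,u^2\sim[\te]\,u$.
\end{proposition}
\pf Identify a neighbourhood of the diagonal with a ball bundle in $T\Si$, by $v\mapsto(\exp_yv,y)$. Parallel transport and $\Gamma$ identify $B^\pm$ there with the Bott bundles. Give $B^\pm$ invariant connections which are those of the Bott bundles for $|v|\le\delta$, and which coincide for $d(x,y)\ge\delta$. By the equivariant homotopy formula, the two pull-backs of $\kappa\Td$ to the ball bundle of $T\Si^\ga$ differ by a $d_X$-exact form. The definition of $\Td$ therefore gives
\begin{equation}\label{thom}
\int_{x\in\Si^\ga}(\kappa\Td)(x)\,\big(\ch(B^+)-\ch(B^-)\big)(x,y)=\kappa(y)+d_X\om'(y)\ ,
\end{equation}
with $\om'$ invariant and supported on small triples.

(i) The chain $\tau\backslash\beta$ is the sum over $\ga e^X=g$ of the integrals of $\kappa\Td$ against the difference, for $B^+$ and $B^-$, of traces $\tr(\prod_l\tilde w_l\,g)$. Here $\tilde w_l$ maps the fibre at $(e^{t_{l+1}X}x,y_{l+1})$ to the fibre at $(e^{t_lX}x,y_l)$, and the $y_l$ are parameters. Define $u$ by replacing $\tilde w_l$ with the composite
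$$
(e^{t_{l+1}X}x,y_{l+1})\ \stackrel{\tilde w}{\longrightarrow}\ (e^{t_{l+1}X}x,y_l)\ \stackrel{U}{\longrightarrow}\ (e^{t_lX}x,y_l)\ ,
$$
where $U$ is the transport attached to $\phi(x)=(x,y_l)$. This composite is closed, and equals $1$ on $\{s_l=0,\ y_l=y_{l+1}\}$. So $u\sim\tau\backslash\beta$ by (\ref{hom2}). The contributions of $B^+$ and $B^-$ cancel unless the path $e^{tX}x$, $t_0\le t\le t_0+1$, comes within $\delta$ of some $y_l$. All integrands therefore have compact support.

Consider a point $(g,y)$ of $I_m$ with $[g]_y\subset U_z$, and take $(\ga,X)$ from Lemma \ref{lchart}(iii). By Lemma \ref{lchart}(ii), no other pair contributes. The connections over $\Si\times\{y\}$ are invariant under $\ga$ and $e^{tX}$, so the traces of the products of transports are $\ch(B^\pm)(\ga,X)$. Thus $u$ is the value at $y$ of the degree zero part of (\ref{thom}). As $X_\Si(y)=0$ and $\|X\|_y<\delta$, this value is $1$.

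(ii) We have $u\,\tau\sim\pr_{2*}(\beta\,(\tau\times\tau))$. Two triples contributing to $\beta\,(\tau\times\tau)$ have base points at distance at most $5\delta$. By Lemma \ref{lchart}(ii) they have the same $(\ga,X)$. So $\tau\times\tau$ may be replaced here by the cochain (\ref{tau}) on $\Si\times\Si$ with density $(\kappa\Td)(x)(\kappa\Td)(y)$. The proof of Lemma \ref{ltau} replaces $\beta$ by $\ch(B^+)-\ch(B^-)$, with a primitive supported near the diagonal. Then (\ref{thom}) gives $u\,\tau\sim\tau_{\kappa^2\Td}$. Hence
$$
[\te]\,(u-1)\,\tau\sim\tau_\om\ ,\qquad\om=\te_P\,\kappa(\kappa-1)\Td\ .
$$
On the support of $\te_P\kappa$ we have $|\nu^P(X)|<\delta$, by the slice property. Therefore $|X_M|\ge\delta$ on the support of $\om$. There $d_XX^\flat$ is invertible, and $\om=d_X(X^\flat(d_XX^\flat)^{-1}\om)$. We conclude that $[\te]u\,\tau\sim[\te]\,\tau$. Evaluating both sides on $\beta$ and using Lemma \ref{ldiag} gives (ii). \cqfd

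\begin{proposition}\label{pone}
If $\te$ is supported in $U_z$, then $[\te]^2(1-u)$ is the differential of a family of chains which is smooth off the sets $I_m$.
\end{proposition}
\pf Put $v=1-u$. By Proposition \ref{pu}(ii), $[\te](v-v^2)=\partial b$ for a smooth chain $b$. By Proposition \ref{pu}(i), $[\te]v^N$ vanishes to order $N$ on every $I_m$. For $N\ge2$ set
$$
H_N=\sum_{j=0}^{N-2}[\te]v^jb+\eta\,[\te]^2v^N\ ,\qquad J_N=\eta\,[\te]v^{N-1}b\ .
$$
By Lemma \ref{lhom}(iii), their class of differentiability tends to infinity with $N$. Since $\partial\eta=1$,
$$
\partial H_N=[\te]^2v\ ,\qquad H_{N+1}-H_N=\partial J_N\ .
$$
Take the family equal to $H_N+(\partial+d_\la)(\chi_+(\la-N)J_N)$ for $\la\in[N,N+1]$. \cqfd

\section{Index theorem}\label{sind}

Let $V=V^+-V^-$ be a virtual $G$-bundle on $\Si$ representing the image of the symbol class of $D$ under $K^0_G(T^*M)\to K^0_G(\Si)$. It is obtained by the usual clutching construction. We use two theorems of Kasparov.
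\begin{itemize}
\item The class $[D]$ is the product of its symbol class with the Dolbeault class of $T^*M$ \cite{K2}. Hence $i_*[D]=[V]\cap[D_\Si]$, where $D_\Si$ is the spin$^c$ Dirac operator of $\Si$.
\item The product of the local Bott element $[B^+]-[B^-]$ with $[D_\Si]$, taken in the second variable, is $1\in RKK^G(\Si;\cc,\cc)=K^0_G(\Si)$ \cite[Theorem 4.8]{K1}.
\end{itemize}
Together they say that the family of operators obtained by twisting $D$ with $B^+-B^-$, parametrized by $x\in\Si$, has index $[V]$.

\begin{proposition}\label{pfam}
$\beta/\mathbf a\approx\Ch(V)$.
\end{proposition}
\pf Let $W$ be a $G$-bundle on $\Si$ containing $S^*$ as a summand, with a kernel $w$ extending that of $S^*$. Consider smooth invariant fields $x\mapsto A_x$ of pseudodifferential operators of order $0$ and bounded propagation on $E\otimes W_x$. Let $\Qc$ be the unital algebra of quadruples $(A^+,A^-,C^+,C^-)$ of such fields, subject to two conditions: $A^+-A^-$ and $C^+-C^-$ have order $-1$, and the kernels of $A^\pm_x-C^\pm_x$ are supported within a bounded distance of $\pi(x)$. The expression
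\begin{multline*}
\mathbf{tr}\big(g;A_{0,x_0}w(x_0,x_1),\dots,A_{m,x_m}w(x_m,x_{m+1})\big)\\
-\mathbf{tr}\big(g;C_{0,x_0}w(x_0,x_1),\dots,C_{m,x_m}w(x_m,x_{m+1})\big)\ ,
\end{multline*}
with the difference taken before the trace, is a closed cochain on $\Qc$ with values in families of chains. By Lemma \ref{lhom}(i), it defines an additive map on $K_0(\Qc)$, modulo $\approx$. Its value on the idempotent $(\rho(p),\rho(p_-))$ is $\beta/\mathbf a$.

Let $\Jc$ be the ideal where $A^-=C^\pm=0$. Apply the split exactness of $K_0$ twice. This shows that $K_0(\Qc)$ is the direct sum of $K_0(\Jc)$ and of the $K_0$ groups of the subalgebras $\{A=C\}$ and $\{A^+=A^-,\ C=0\}$. The cochain vanishes on these two subalgebras.

The algebra $\Jc$ is dense and closed under holomorphic functional calculus in the $C^*$-algebra of invariant continuous fields of compact operators on $L^2(E)\otimes W_x$. As $W$ grows, the inductive limit of these $C^*$-algebras is Morita equivalent to $C(G\backslash P)\rtimes K$, with $P$ taken over $\Si$. Its $K_0$ is $K^0_G(\Si)$. The component of our idempotent in $K_0(\Jc)$ is the index of the twisted family, that is, $[V]$.

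For $W$ large enough, this component is therefore the difference of two fields of smoothing projections with ranges $V^+$ and $V^-$. On these, $\mathbf{tr}\approx\tr_0$ by (\ref{fam}). Finally $\tr_0$ gives $\Ch(V^\pm)$, computed with the compression of $w$. \cqfd

We can now define the terms of (\ref{main}). Cover $K$ by finitely many sets $U_{z_j}$, with cut-off forms $\kappa_j$. Choose smooth central functions $\te_j$ supported in $U_{z_j}$, with $\sum_j\te_j^2=1$.

\begin{definition}\label{dloc}
The partition of unity and the index density are the forms on $M^\ga$
$$
\Theta(\ga,X)=\sum_j\kappa_j(\ga,X)\,\te_j\big(\ga e^{-R^P(X)}\big)^2\ ,\qquad\mathrm I(D)=\int_{\Si^\ga/M^\ga}\Td\ \ch(V)\ .
$$
Let $\mathbf e_m=\eh(y_0)\cdots\eh(y_m)\in\cinfc(M^{m+1})\rtimes T\Dc$. For $X\in\mathfrak g$, let $\tilde{\mathbf e}_m$ be its image under the homomorphism $f\mapsto\tilde f$, formed on $M$ with the flow of $X$. Then $\ch_n(e,X)$ is the component in $\Om_c(M)\hat\otimes\,\Om^n\Dc$ of
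$$
\oint\Big(\sum_{l=0}^m(\sh^*)^l\big(s_m\,\tilde{\mathbf e}_m\big)\Big)_{m\ge0}\ ,
$$
where $\oint$ is given by (\ref{oint}).
\end{definition}

\begin{theorem}\label{tind}
Let $D$ be a $G$-invariant elliptic pseudodifferential operator. The functions $\ch_n^{\loc}(D)$ of (\ref{main}) are smooth and compactly supported. They form a cycle, which is entire over every admissible completion $\Bc$, and
$$
\ch\circ\mu(D)=[\ch^{\loc}(D)]\qquad\mbox{in}\ HP_0(\Dc)\ \mbox{and in}\ HE_0(\Bc)\ .
$$
\end{theorem}
\pf Fix $j$, and take the objects of section \ref{sloc} for $z=z_j$ and $\te=\te_j$. Reparametrize the family of Proposition \ref{pone} so that its differentiability grows fast enough for its product with $\mathbf a$ to be a family. Then
$$
[\te]^2\mathbf a\ \approx\ [\te]^2(\tau\backslash\beta)\,\mathbf a\ \approx\ [\te]^2(\beta/\mathbf a)\,\tau\ \approx\ [\te]^2\Ch(V)\,\tau\ \sim\ \tau_{\te_P^2\,\kappa\,\Td\,\ch(V)}\ .
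$$
The four steps use Proposition \ref{pone}, Lemma \ref{ldiag}, Proposition \ref{pfam} and Lemma \ref{ltau} respectively.

All four primitives are tame. The first is smooth off $I_m$. The second comes from $(\tau\times\mathbf a)\circ L$, which is singular only where the sequence $y$ is constant; all the $x_l$ then lie within $3\delta$ of it. The third is supported in the support of $\tau$, and the fourth is smooth.

By Lemma \ref{lhom}(ii), $\sum_j[\te_j]^2=\Ch(\cc,\chi^2)\sim1$. Summing over $j$, we find that $\mathbf a-\tau_{\Theta\Td\,\ch(V)}$ is the differential of a tame family. By Proposition \ref{pred}, $\langle\tau_{\Theta\Td\,\ch(V)},e\rangle$ represents $\ch\circ\mu(D)$ in both theories. It is smooth and entire by Lemma \ref{lest}.

It remains to write this cycle out. The cochain is even, so only the terms $s_lx_l$ of $\xi$ survive under $\oint$. These are the shifts of $s_mx_m$, and they produce $\ch_n(e,X)$. Both $\Theta$ and $\ch_n(e,X)$ come from $M$. Integration over the fibres of $\Si^\ga\to M^\ga$ then gives (\ref{main}). \cqfd

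\begin{corollary}\label{ctr}
If $G$ is unimodular, formula (\ref{trace}) holds for every conjugation invariant distribution $\varphi$.
\end{corollary}
\pf For a smooth cochain $\al$, the map $f\mapsto\varphi(\al_m(\cdot\,;f))$ is an invariant distribution on $\Si_m$. It therefore depends only on the average of $f$ over $G$. All the functions $c(y_l)^2$ have average $1$. So the forms $\varphi(\al_m(\cdot\,;c(y_0)^2))$ make up a cyclic form. Let $\ell(\al)$ be its image under $\oint$. By Lemma \ref{lint}, $\ell$ vanishes on exact cochains.

Let $w(y,y')=\int_Gc(h^{-1}y)c(h^{-1}y')\,dh$, which is a kernel for the trivial line bundle. The component of $\mathbf e_m$ in $\Om^0\Dc$ is
$$
c(y_0)\,w(y_0,y_1)\cdots w(y_{m-1},y_m)\,c(g^{-1}y_m)\ ,
$$
and its average is $\Ch(\cc,w)_m$. For $\al$ closed and even, it follows that $\varphi(\langle\al,e\rangle)=\ell(\Ch(\cc,w)\al)=\ell(\al)$. For $\al=\tau_{\Theta\Td\,\ch(V)}$, the cyclic form defining $\ell(\al)$ is constant, and equal to the right-hand side of (\ref{trace}). \cqfd

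\begin{remark}\textup{Suppose $M$ is oriented and of even dimension, $G$ preserves the orientation, and $D$ is the Dirac operator of a Clifford module $E$. Then $\Si$, $S$ and $V$ are associated to the Clifford frames of $E$, and we may use the induced connections. The form $\mathrm I(D)$ is then a characteristic form. Localizing in one fibre of $\Si$, as for (\ref{J}), shows that it belongs to the function
$$
Y\mapsto\mathrm{Eul}(Y|_{TM^\ga})\,\frac{\Str_E(\ga e^Y)}{\det_{TM}(1-\ga e^Y)}\ .
$$
So $\mathrm I(D)$ is the integrand $\widehat A(M^\ga)\,\ch(E/S,\ga)/\ch(S_N,\ga)$ of \cite{P}, with its normalizing constant, evaluated on the equivariant curvatures.}
\end{remark}

\begin{example}\textup{For $X=0$ we have $\tilde{\mathbf e}_m=\prod_l(\eh-dt_l\,d_M\eh)$. Using $\eh\,d_M\eh=(d_M\eh)(1-\eh)$, formula (\ref{oint}) gives
$$
\sum_n\ch_n(e,0)=\eh+\sum_{k\ge1}\frac{(-1)^k}{k!}\Big(\eh-\frac12\Big)(d_M\eh)^{2k}\ .
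$$
Thus $\ch_n(e,0)$ is the form $\ch_n(e)$ of \cite[Definition 5.2]{P}. If $G$ is discrete, then $X=0$, and $\Theta=1$ by Lemma \ref{lchart}(iii). In that case the theorem says that Perrot's pointwise limit is an entire cycle, and that it does represent $\ch\circ\mu(D)$.}
\end{example}

\begin{example}\textup{If $G$ is compact, of volume one, we take $c=1$. The function in (\ref{trace}) is then central, so it is the character of the index. We recover the formulas of Berline and Vergne \cite{BV} near the various points $\ga$, glued together by $\Theta$.}
\end{example}

\begin{example}\textup{Let $G=\rr^2$ act on itself, and let $D$ be the Dirac operator. Only $\ga=0$, $X=g$ contributes, and $\mathrm I(D)$ is a constant. Choosing a single $\te_j$ to be nonzero near $1\in K$, we get
$$
\ch^{\loc}_n(D)(\gt)=\mathrm I(D)\,f(|g|^2/\delta^2)\int_{\rr^2}\ch_n(e,g)(\gt)\ .
$$
The pointwise limit of \cite{P} agrees with this function on the null set $\{g=0\}$ and vanishes elsewhere. The terms with $X\ne0$ are what makes (\ref{main}) a cycle over $\Dc$.}
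\end{example}

\end{document}
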